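# One Gaussian free field for all times in an interlacing particle system with arbitrary jump rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the push–block growth model of Borodin and Ferrari with an arbitrary jump rate on each level, the rates being bounded away from zero and infinity. For two rates, Duits proved that the height fluctuations at one large time converge to the Gaussian free field. We prove that the fluctuations at any finite collection of macroscopic times converge jointly to a single realization of that field, carried along the characteristics. For equal rates we also prove the pointwise version of this statement, which is Conjecture 1.4 of Borodin and Ferrari.

## 1. Introduction

Borodin and Ferrari [BF] introduced a growing random surface built from interlacing particles that block and push each other. For equal jump rates they identified its fluctuations with the Gaussian free field. Their result covers *space-like* configurations of points, in which later times are observed on lower levels. They conjectured that this restriction can be removed [BF, Conjecture 1.4]. Duits [D1] then treated two jump rates at a single time. He found the Gaussian free field again, although the limit shape is not smooth.

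The theory at a single time is now well developed. It includes other kernels [K1], non-colliding processes [D2], Schur generating functions [BG], periodic and random layered weights [BL, Z], and tilings of polygons [P, H]. These methods start from exact descriptions of the joint law, and no such description is known for the push–block dynamics at time-like separations.

Space-like correlations do not determine the time-like ones. Kuan [K2] constructed a non-commutative walk that agrees with the particle system on space-like paths, but whose limit differs from the conjectured one. Slow decorrelation along characteristics was established for Gaussian $q\to1$ limits of related models [BCT, BCF]. For the particle system itself, stationary measures [T] and hydrodynamic limits [LT] are known. To our knowledge the conjecture has remained open, even after smoothing with test functions.

We extend the theorem of [D1] to arbitrary rates and arbitrary collections of times, and we prove the conjecture. The result also explains why the field in [D1] is insensitive to the line separating the two rates: it is already present in the slow region at early times, and afterwards it is only transported.

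The main step is a Boltzmann–Gibbs principle in the sense of Brox and Rost [BR]. After integration in time, the current may be replaced by a linear function of the height gradient. As in Kipnis and Varadhan [KV], the Dirichlet form reduces this to an estimate at a fixed time. That estimate concerns the mean current in a box of size $\ell$ with *random* boundary conditions, and it is needed with precision $o(1/\ell)$. We obtain it by bounding the inverse Kasteleyn matrix of the random domain in $L^1$ by monomer correlations.

## 2. Statement of results

### 2.1 The model

Level $m\ge1$ carries particles $x_1^m<\dots<x_m^m$, subject to $x_k^{m+1}<x_k^m\le x_{k+1}^{m+1}$. Initially $x_k^m=k-m-1$. Every particle on level $n$ has an exponential clock of rate $a_n$. When the clock of the particle at $(x,n)$ rings, nothing happens if $(x+1,n-1)$ is occupied. Otherwise the maximal run of particles $(x,n),(x,n+1),\dots$ moves one step to the right.

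Let $L$ be a large parameter. The rates may depend on $L$, and our only assumption is
$$0<a_-\le a_m\le a_+<\infty$$
with $a_\pm$ fixed. The height function is $h(x,m,t)=\#\{k: x_k^m(t)\ge x\}$. We write $\hat Y=Y-\mathbb EY$ and $\|Y\|_p=(\mathbb E|Y|^p)^{1/p}$. All times $t=L\tau$ have $\tau$ in a fixed compact interval of $(0,\infty)$.

### 2.2 The complex structure

Put $a(s)=a_{\lceil Ls\rceil}$. For $z$ in the upper half plane $\mathbb H$ let
$$F(z\mid\xi,\mu,\tau)=\tau z+\int_0^\mu\log(z-a(s))\,ds-(\xi+\mu)\log z .$$
Let $\mathcal D_\tau$ be the set of $(\xi,\mu)$ for which $F$ has a critical point $\Omega\in\mathbb H$. Let $J$ be the Jacobian of $(\xi,\mu)\mapsto\Omega$. With $a=a(\mu)$, set
$$\alpha=a-2\operatorname{Re}\Omega,\qquad \beta=|\Omega-a|^2/a .$$
We call $(m-1)/L\le\mu\le m/L$ the $m$-th *strip*.

**Proposition 2.1.** *The critical point is unique, and $\Omega:\mathcal D_\tau\to\mathbb H$ is a homeomorphism with $J>0$. For $\Omega$ in a compact set the following hold, uniformly in $L$, $\tau$ and the rates. The map $\Omega$ is locally Lipschitz, its inverse is Lipschitz, and in each strip it is smooth with bounded derivatives. Moreover,*
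$$(\Omega-a)\partial_\mu\Omega=-a\,\partial_\xi\Omega,\qquad \partial_\tau\Omega-\alpha\,\partial_\xi\Omega+\beta\,\partial_\mu\Omega=0, \tag{2.1}$$
*and $\beta J$ is continuous across the strips.*

The curves on which $\Omega$ is constant are the *characteristics*. At a site $v=(x,m)$ and time $t$, functions of $(\xi,\mu,\tau)$ are evaluated at $(x/L,m/L,t/L)$, within the $m$-th strip.

### 2.3 Gaussian free field

For $f\in C_c(\mathbb H)$ and $\phi\in C_c^2(\mathbb H)$ define
$$X_t(f)=\frac1{L^2}\sum_v f(\Omega(v,t))\,J(v,t)\,\hat h(v,t),\qquad \langle h-\mathbb Eh,\phi\rangle_t=\sqrt\pi\,X_t(-\Delta\phi).$$
This is the pairing of [D1]. Write $\|\phi\|_\nabla^2=\int_{\mathbb H}|\nabla\phi|^2$.

**Theorem 2.2.** *For real $\phi_1,\dots,\phi_n\in C_c^2(\mathbb H)$ and any times $t_1,\dots,t_n$,*
$$\lim_{L\to\infty}\mathbb E\exp\Big(i\sum_{k=1}^n\langle h-\mathbb Eh,\phi_k\rangle_{t_k}\Big)=\exp\Big(-\tfrac12\|\phi_1+\dots+\phi_n\|_\nabla^2\Big).$$

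Thus the fluctuations at all times converge to the same Gaussian free field. The main theorem of [D1] is the case $n=1$, with rate $1$ up to level $L\mu_0$ and rate $2$ above it. (Rounding $L\mu_0$ has no effect, by Lemma 4.1.) The passage between different times is provided by the next theorem.

**Theorem 2.3.** *For $f\in C_c(\mathbb H)$ we have $\sup_{s,t}\|X_t(f)-X_s(f)\|_2\to0$ as $L\to\infty$. If all $a_m=1$ and $f$ is smooth, the supremum is $O(L^{-c})$ for some $c>0$.*

For equal rates we can remove the test functions.

**Theorem 2.4.** *Let all $a_m=1$. Take points $(\xi_k,\mu_k)\in\mathcal D_{\tau_k}$, $1\le k\le n$, whose images $\Omega_k$ are pairwise distinct, and sites $v_k=L(\xi_k,\mu_k)+O(1)$. Then*
$$\lim_{L\to\infty}\mathbb E\prod_{k=1}^n\sqrt\pi\,\hat h(v_k,L\tau_k)=\sum_{\text{pairings}}\ \prod_{\{k,l\}}\Big(-\frac1{2\pi}\log\Big|\frac{\Omega_k-\Omega_l}{\Omega_k-\overline{\Omega}_l}\Big|\Big), \tag{2.2}$$
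*where the sum is over pairings of $\{1,\dots,n\}$ and is zero for odd $n$.*

This is [BF, Conjecture 1.4]. The complex coordinate used there is $1-\overline\Omega$, which gives the same Green's function. Theorem 1.3 of [BF] proves (2.2) when $\tau_1\le\dots\le\tau_n$ and $\mu_1\ge\dots\ge\mu_n$. We use it only for equal times. We do not prove a pointwise statement for unequal rates.

### 2.4 Determinantal point processes

We use two facts from [BF, Section 2], both at a fixed time. Let $\mathsf s_m$ be the total displacement of level $m$.

First, the lowest $N$ levels form a Schur process. Their law is
$$\mathbb P_t=(\text{a positive function of level }N)\times\prod_{m\le N}a_m^{\mathsf s_m-\mathsf s_{m-1}}, \tag{2.3}$$
and $\mathsf s_m$ is Poisson with mean $t(a_1+\dots+a_m)$.

Second, the particles form a determinantal process. Put $\Phi_{(x,m)}(z)=z^{-x-m}\prod_{k\le m}(z-a_k)$. For sites $u,v$ on levels $m_u,m_v$, the kernel in the variables of [D1] is
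$$K(u;v)=-\frac{\mathbf 1_{m_u<m_v}}{2\pi i}\oint_{\Gamma_0}\frac{\Phi_u(w)}{\Phi_v(w)}\frac{dw}w+\frac1{(2\pi i)^2}\oint_{\Gamma_0}\oint_{\Gamma_a}\frac{e^{tw}\Phi_u(w)}{e^{tz}\Phi_v(z)}\frac{dz\,dw}{w(w-z)}. \tag{2.4}$$
The contours are positively oriented and have disjoint interiors. The contour $\Gamma_0$ surrounds $0$, and $\Gamma_a$ surrounds the rates.

### 2.5 Overview of the rest of the paper

Section 3 proves Proposition 2.1. Sections 4, 5 and 6 prove Theorems 2.3, 2.2 and 2.4, assuming Propositions 4.2 and 4.3. Those two propositions are proved in Section 7. The steepest descent analysis is postponed to Section 8.

A *bulk site* is one whose image under $\Omega$ lies in a fixed compact set. After enlarging that set, all sites within distance $cL$ of a bulk site are bulk sites as well. The lowest $N$ levels evolve autonomously, and we keep only these, with $N$ a large multiple of $L$.

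Constants in $\lesssim$ and $O(\cdot)$ are uniform in $L$, the time, the rates and the bulk sites. The exponent $A$ is arbitrarily large, $\varepsilon>0$ is arbitrarily small, and constants may depend on both. We write $e_1=(1,0)$ and $e_2=(0,1)$.

## 3. Proof of Proposition 2.1

The equation $F'(z)=0$ reads $\Theta(z)=\xi$, where
$$\Theta(z)=\tau z+\int_0^\mu \frac{a(s)}{z-a(s)}\,ds.$$
If $n$ distinct rates occur, this is a real polynomial equation of degree $n+1$. It has a real root between any two consecutive poles, so it has at most one root in $\mathbb H$. Taking imaginary and real parts, $z\in\mathbb H$ is a root exactly when
$$\tau=\int_0^\mu\frac{a\,ds}{|z-a|^2},\qquad \xi=\int_0^\mu\frac{a(2\operatorname{Re}z-a)}{|z-a|^2}\,ds .$$
These equations determine $(\xi,\mu)$ as a Lipschitz function of $z$ on compact sets. They also give
$$\operatorname{Re}\Theta'(\Omega)=\int_0^\mu\frac{2a(\operatorname{Im}\Omega)^2}{|\Omega-a|^{4}}\,ds\ge c.$$
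The regularity statements now follow from Rouché's theorem and the implicit function theorem. Differentiating $\Theta(\Omega)=\xi$ yields
$$\partial_\xi\Omega=\frac1{\Theta'},\qquad\partial_\mu\Omega=-\frac{a}{(\Omega-a)\Theta'},\qquad\partial_\tau\Omega=-\frac\Omega{\Theta'} .$$
This gives (2.1) and $\beta J=\operatorname{Im}\Omega/|\Theta'(\Omega)|^2$. ∎

## 4. The variance of $X_t-X_s$

### 4.1 Moves and currents

For $v=(x,m)$, and with $h(\cdot,0)=0$, put
$$\eta(v)=h(x,m)-h(x+1,m),\qquad d(v)=h(x+1,m)-h(x+1,m-1).$$
Both take values in $\{0,1\}$, and $\eta$ is the occupation variable. We write $\eta_t$ for the configuration at time $t$.

A *move* $\sigma=(x;n,m)$ takes particles from $(x-1,i)$ to $(x,i)$ for $n\le i\le m$. It raises $h$ by one at these $|\sigma|=m-n+1$ sites $(x,i)$. Its *top* is $(x,m)$ and its *bottom* is $(x,n)$. Its rate $a_\sigma$ is $a_n$ if these particles are present and the sites $(x,n-1)$ and $(x-1,m+1)$ are empty. Otherwise $a_\sigma=0$. A move with $|\sigma|=1$ is a *flip*.

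With $\nabla_\sigma g=g\circ\sigma-g$, the generator and the Dirichlet form are
$$\mathcal Lg=\sum_\sigma a_\sigma\nabla_\sigma g,\qquad \mathcal E_t(g)=\mathbb E\sum_\sigma a_\sigma|\nabla_\sigma g|^2(\eta_t).$$
Let $\mathcal E_t^U$ be the part of the sum that comes from flips at sites of a set $U$. The current $j(v)=\mathcal Lh(v)$ equals
$$j(x,m)=\sum_{n\le m}a_n\,\eta(x-1,m)\cdots\eta(x-1,n)\big(1-\eta(x,n-1)\big). \tag{4.1}$$
The central object of the paper is the current minus its linearization,
$$W(v)=j(v)+\alpha\,\eta(v)+\beta\,d(v).$$

As in [T, LT], clocks may be attached to sites. A ring at $y=(x,n)$, at rate $a_n$, applies the map $T_y$ given by
$$h(x,i)\mapsto\max\big\{h(x,i),\ \min\big(h(x-1,n),\,1+h(x+1,n-1)\big)\big\},\qquad i\ge n .$$
This map performs the allowed move with bottom $y$, if there is one. It preserves the order of height functions and satisfies $T_yh\ge h$. Hence heights are increasing functions of the initial heights and of the set of rings.

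**Lemma 4.1.** *For each level $m\le N$ we have $\|\sum_xb_x\hat h(x,m)\|_2\lesssim L\max|b_x|$. In particular $\|X_t(f)\|_2\lesssim\|f\|_\infty$ for $f$ supported in a fixed compact set.*

*Proof.* Increasing functions of a Poisson process are positively correlated [LP, Chapter 20]. So all covariances of heights are nonnegative, and the variance is at most $\max b_x^2\cdot\operatorname{Var}\mathsf s_m$. ∎

### 4.2 Estimates at a fixed time

In the next two propositions, $b_v$ are deterministic real weights supported on bulk sites.

**Proposition 4.2.**

1. *A vertical segment of $k$ sites containing a bulk site is fully occupied with probability $O(k^{-A})$.*
2. *In the bulk, $\mathbb Ej(v)=\operatorname{Im}\Omega/\pi+o(1)$. Covariances between the variables $\eta,d$ at distance $r$ are $O((1+r)^{-2})$.*
3. $\|\sum b_v\hat W(v)\|_2^2\lesssim\sum b_v^2$.

By part 1, for every $p$,
$$\mathbb E\sum_{\sigma\text{ meeting the bulk}}a_\sigma|\sigma|^p\lesssim L^2 . \tag{4.2}$$

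**Proposition 4.3.** *There are $\gamma\in(0,1)$ and finite constants $\kappa(\ell)$ with the following properties. Let $1\le \ell\le L^{1/40}$, let $U$ be the $2\ell$-neighborhood of the support of $b$, and put $\|b\|_*^2=\sum_v\max_{|v'-v|\le2\ell}b_{v'}^2$. Then for every square integrable $g=g(\eta_t)$,*
$$\Big|\operatorname{Cov}\Big(g,\sum b_vW(v)\Big)\Big|\lesssim\|b\|_*\Big(\ell^{-\gamma}\|\hat g\|_2+\sqrt{\kappa(\ell)\,\mathcal E^U_t(g)}\Big). \tag{4.3}$$
*For a single bulk site $v$, with $U$ its $2\ell$-neighborhood,*
$$|\operatorname{Cov}(g,\eta(v))|+|\operatorname{Cov}(g,d(v))|\lesssim\ell^{-\gamma}\|\hat g\|_2+\sqrt{\kappa(\ell)\,\mathcal E^U_t(g)} . \tag{4.4}$$
*If all $a_m=1$, one may take $\kappa(\ell)=C\ell^C$.*

We will sum by parts on a length scale $\lambda(v)$. This scale is $L$, except in Lemma 6.3 where it is $k+|v-v_0|$. The symbol $\mathcal R$ denotes any sum over bulk sites of the form
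$$\mathcal R=\sum_v\Big(O(\lambda^{-2})\,\hat\eta(v)+O(\lambda^{-2})\,\hat d(v)+O(\lambda^{-3})\,\hat h(v)\Big)$$
with deterministic coefficients. Proposition 4.2(2) gives $\|\sum b_v\hat\eta(v)\|_2^2\lesssim\log L\sum b_v^2$, and likewise for $d$. Together with Lemma 4.1, this shows that $\|\mathcal R\|_2\lesssim L^{-1}\sqrt{\log L}$ when $\lambda=L$.

**Lemma 4.4.** *Let $P,Q$ be supported in the bulk and smooth in each strip, with derivatives of order $i\le2$ bounded by $C(L/\lambda)^{1+i}$. Suppose that $Q$ is continuous across the strips. Then*
$$\frac1L\sum_v(P\hat\eta+Q\hat d)=\frac1{L^2}\sum_v(\partial_\xi P-\partial_\mu Q)\,\hat h+\mathcal R .$$

*Proof.* We have $\sum P\eta=\sum(P(v)-P(v-e_1))h(v)$. Since $h(v+e_1-e_2)=(h-\eta-d)(v)$, we also have
$$\sum Qd=-\sum\big(Q(v)-Q(v-e_2)\big)(h-\eta-d)(v).$$
Each difference is taken within one closed strip, so Taylor's formula applies. ∎

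### 4.3 Proof of Theorem 2.3

By Lemma 4.1 we may assume that $f$ is smooth. Let $\rho=f(\Omega)J$. By (2.1), the measure $\rho\,d\xi\,d\mu$ is transported by the velocity field $(-\alpha,\beta)$. Hence in each strip
$$\partial_\tau\rho=\partial_\xi(\alpha\rho)-\partial_\mu(\beta\rho).$$
Write $j=W-\alpha\eta-\beta d$ and apply Lemma 4.4 with $P=\alpha\rho$ and $Q=\beta\rho$. The terms containing $\hat h$ cancel, and
$$(\partial_t+\mathcal L)X_t=\frac1L(V_t+\mathcal R),\qquad V_t=\frac1L\sum_v\rho\,\hat W(v).$$
So $X_{t_2}-X_{t_1}$ is the sum of $L^{-1}\int_{t_1}^{t_2}(V_t+\mathcal R)\,dt$ and a martingale increment. A move changes $X_t$ by $O(|\sigma|/L^2)$, so the martingale increment has variance $O(1/L)$ by (4.2).

Fix $s$ and put $g_t=\mathbb E[V_s\mid\eta_t]$ for $t\ge s$. Both $\mathbb P_t$ and $g_t\mathbb P_t$ solve the forward equation. Since $g_t$ and the total jump rate are bounded, we may differentiate term by term:
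$$\frac d{dt}\mathbb Eg_t^2=\mathbb E\big[2g_t\mathcal Lg_t-\mathcal L(g_t^2)\big]=-\mathcal E_t(g_t).$$
Thus $\|g_t\|_2^2$ and $\int\mathcal E_t(g_t)\,dt$ are at most $\|V_s\|_2^2$, which is $O(1)$ by Proposition 4.2(3).

Now $\mathbb E[V_sV_t]=\operatorname{Cov}(g_t,V_t)$. By (4.3) and Cauchy–Schwarz,
$$\int_s^{t_2}|\mathbb E[V_sV_t]|\,dt\lesssim L\ell^{-\gamma}+\sqrt{\kappa(\ell)L}.$$
Integrating over $s$, we obtain
$$\|X_{t_2}-X_{t_1}\|_2^2\lesssim\ell^{-\gamma}+\sqrt{\kappa(\ell)/L}+L^{-1}.$$
Let $L\to\infty$ and then $\ell\to\infty$. For equal rates, take $\ell$ to be a small power of $L$. ∎

## 5. Gaussian fluctuations

### 5.1 Integration by parts

For $\phi\in C_c^\infty(\mathbb H)$ put $\tilde\phi(z)=\phi(z)/\operatorname{Im}z$ and $\psi=\tilde\phi\circ\Omega$. Define
$$\mathcal L_\psi g=\sum_\sigma\psi(\text{top of }\sigma)\,a_\sigma\nabla_\sigma g,\qquad V^\psi=\sum_v\big(\psi(v)-\psi(v-e_2)\big)\hat W(v).$$

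**Lemma 5.1.** *Suppose that the derivatives of $\tilde\phi$ of order $i=1,2,3$ at $\Omega(v)$ are $O((L/\lambda(v))^i)$. Then for bounded $g$,*
$$\mathbb E[\mathcal L_\psi g]=\mathbb E\big[g\,\big(X_t(-\Delta\phi)-V^\psi+\mathcal R\big)\big].$$

*Proof.* By (2.3), the move $(x;n,m)$ multiplies the probability by $a_n/a_{m+1}$. A configuration is the result of a move with top $(x,m)$ if and only if $(x,m)$ is occupied and $(x-1,m+1)$ is empty, and that move is then unique. On the other hand, by (4.1) the total rate of the moves with top $(x,m)$ is
$$j(x,m)-j(x,m+1)+a_{m+1}\eta(x-1,m+1)\big(1-\eta(x,m)\big).$$
Subtracting outflow from inflow gives $\mathbb E[\mathcal L_\psi g]=\mathbb E[g\Lambda]$, where
$$\Lambda=\sum_{x,m}\psi(x,m)\Big[j(x,m+1)-j(x,m)+a_{m+1}\big(\eta(x,m)-\eta(x-1,m+1)\big)\Big].$$
Taking $g=1$ shows that $\Lambda$ is centered.

We have $\eta(x,m)-\eta(x-1,m+1)=(\eta+d)(x,m+1)-(\eta+d)(x-1,m+1)$. Summing by parts and substituting $j=W-\alpha\eta-\beta d$, we find
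$$\Lambda=-V^\psi+\frac1L\sum_v(P\hat\eta+Q\hat d)+\mathcal R,$$
where $P=\alpha\,\partial_\mu\psi-a\,\partial_\xi\psi$ and $Q=\beta\,\partial_\mu\psi-a\,\partial_\xi\psi$. By (2.1),
$$\alpha\,\partial_\mu\Omega-a\,\partial_\xi\Omega=-\overline\Omega\,\partial_\mu\Omega,\qquad\beta\,\partial_\mu\Omega-a\,\partial_\xi\Omega=-\overline\Omega\,\partial_\xi\Omega .$$
Hence $Q$ is continuous, and $Q\,d\xi+P\,d\mu$ is the pullback under $\Omega$ of the form $-2\operatorname{Re}(\bar z\,\partial_z\tilde\phi\,dz)$. With $z=z_1+iz_2$, the exterior derivative of this form is
$$-\big(2\partial_{z_2}\tilde\phi+z_2\Delta\tilde\phi\big)\,dz_1\wedge dz_2=-\Delta\phi\;dz_1\wedge dz_2 .$$
So $\partial_\xi P-\partial_\mu Q=-\Delta\phi(\Omega)J$, and Lemma 4.4 completes the proof. ∎

### 5.2 Proof of Theorem 2.2

By Theorem 2.3 and linearity it suffices to treat $n=1$. By Lemma 4.1 we may take $\phi$ smooth. We use Stein's characterization of the normal law.

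Let $X=X_t(-\Delta\phi)$, $\rho=-\Delta\phi(\Omega)J$ and $g=e^{i\theta X}$. By (4.2), $\mathcal E_t(g)\lesssim L^{-2}$. Hence $\mathbb E[gV^\psi]\to0$ by (4.3). Taylor's formula and (4.2) also give
$$\mathcal L_\psi g=i\theta g\cdot\frac1{L^2}\sum_v\psi\rho\, j(v)+O(1/L)$$
in mean. By Proposition 4.2, the normalized sum converges in mean square to
$$\int_{\mathbb H}\frac{\phi}{\operatorname{Im}z}\,(-\Delta\phi)\,\frac{\operatorname{Im}z}\pi=\frac{\|\phi\|_\nabla^2}\pi .$$
By Lemma 5.1, the function $\chi(\theta)=\mathbb Ee^{i\theta X}$ therefore satisfies
$$\chi'(\theta)=-\pi^{-1}\|\phi\|_\nabla^2\,\theta\chi(\theta)+o(1),$$
locally uniformly in $\theta$. Since $\chi(0)=1$, the theorem follows. ∎

## 6. Pointwise correlations

In this section all $a_m=1$. Every move with top below level $N$ then preserves probability.

**Lemma 6.1.** *In the bulk, $\|\hat h(v,t)\|_p\lesssim\sqrt{\log L}$ for every $p<\infty$.*

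*Proof.* Level $m$ is a Charlier ensemble [BF, Section 1.1], so it is determinantal with a symmetric projection kernel $\Pi$. Hence $h(x,m)$ is a sum of independent Bernoulli variables [HKPV, Theorem 7], and it suffices to bound its variance $\sum_{x_1\ge x>x_2}\Pi(x_1,x_2)^2$.

Pairs with $x_1-x_2\le cL$ contribute $O(\log L)$ by Proposition 4.2(2). The other pairs contribute $O(1)$, because $\sum(x_1-x_2)^2\Pi(x_1,x_2)^2=2\operatorname{Var}\mathsf s_m\lesssim L^2$. ∎

Fix discs $D_1\Subset D_2\Subset D_3\Subset D_4\Subset\mathbb H$ with common center $z_0$, and fix a time $s$. Let $\sum'$ denote summation over the moves whose top is mapped into $D_2$ at time $s$. We first show that a later height is barely influenced by moves away from its characteristic.

**Lemma 6.2.** *Let $t'\ge s$, and let $v'$ be a bulk site at time $t'$ with $\Omega(v',t')\notin D_4$. Put $g_t=\mathbb E[h(v',t')\mid\eta_t]$ for $t\le t'$. Then $\sum'\mathbb E[a_\sigma\nabla_\sigma g_s]\lesssim L^{-c}$.*

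*Proof.* The function $g_t$ is increasing, so $\nabla_\sigma g_t\ge0$. The backward equation and the variance of the martingale $g_t(\eta_t)$ give
$$\sum_\sigma\mathbb E[a_\sigma\nabla_\sigma g_t]=\mathbb Ej(v',t')\lesssim1,\qquad\int_s^{t'}\mathcal E_t(g_t)\,dt\lesssim\log L. \tag{6.1}$$
Choose a smooth $\phi\ge0$ supported in $D_3$ with $\tilde\phi\ge1$ on $D_2$. Let $\psi_t=\tilde\phi(\Omega(\cdot,t))$ and $I(t)=\mathbb E[\mathcal L_{\psi_t}g_t]$. It suffices to bound $I(s)$.

*A nearby time at which $I$ is small.* By Lemma 5.1,
$$I(t)=\operatorname{Cov}\big(h(v',t'),X_t(-\Delta\phi)\big)-\operatorname{Cov}(g_t,V^{\psi_t})+O(L^{-1/2}).$$
The first term varies by $O(L^{-c})$ over $t\in[s,t']$, by Theorem 2.3. Apply (4.3) with $\ell$ a small power of $L$. It shows that the second term is $O(L^{-c})$ whenever $\mathcal E^U_t(g_t)\le L^{-1/3}$.

This condition holds at $t=t'$, since $v'\notin U$. By (6.1) it therefore holds at some $t_1\in[s,\min(t',s+\sqrt L)]$. Finally $I(t')\lesssim L^{-A}$, because only moves of length at least $cL$ contribute to it. Hence $I(t_1)\lesssim L^{-c}$.

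*Passing from $t_1$ to $s$.* By Proposition 4.2(1) we may assume, at a cost $O(L^{-A})$, that no vertical run of $L^\varepsilon$ particles meets the bulk. Put
$$\tilde I(t)=\sum_y\psi_s(y)\,\mathbb E[g_t\circ T_y-g_t].$$
For $t\in[s,t_1]$, the weights that $I$ and $\tilde I$ give to a move differ by $O(L^{-1/2})$. So $|I-\tilde I|\lesssim L^{-1/2}$ by (6.1). The forward and backward equations give
$$\tilde I'(t)=\frac12\sum_{y,y'}\big(\psi_s(y)-\psi_s(y')\big)\,\mathbb E\big[g_t(T_yT_{y'}\eta_t)-g_t(T_{y'}T_y\eta_t)\big].$$
In the absence of long runs, the two maps commute unless $|y-y'|\lesssim L^\varepsilon$. In that case the first factor is $O(L^{\varepsilon-1})$.

Write $g_t(T_yT_{y'}\eta)-g_t(\eta)$ as the sum of two nonnegative increments, one at $\eta$ and one at $T_{y'}\eta$. In the absence of long runs, a configuration has at most $1+L^\varepsilon$ preimages under $T_{y'}$, and each has the same probability as the configuration itself. So (6.1) gives $|\tilde I'(t)|\lesssim L^{4\varepsilon-1}$. Since $t_1-s\le\sqrt L$, the lemma follows. ∎

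**Lemma 6.3.** *Let $f$ be a smooth probability density supported in $D_1$ and radial about $z_0$. Let $\Omega(v_0,s)=z_0+O(1/L)$. Let $Y$ be a product of a fixed number of bulk heights $\hat h(v_i,t_i)$ with $t_i\ge s$ and $\Omega(v_i,t_i)\notin D_4$. Then*
$$\big|\mathbb E\big[(\hat h(v_0,s)-X_s(f))\,Y\big]\big|\lesssim L^{-c}.$$

*Proof.* Let $g=\mathbb E[Y\mid\eta_s]$, so that $\|g\|_2\lesssim L^\varepsilon$. For an allowed move $\sigma$, run the dynamics from $\eta_s$ and from $\sigma\eta_s$ with the same site clocks.

Since $\sigma$ preserves probability, Lemma 6.1 applies to both copies. Outside an event of probability $O(L^{-A})$, all factors of $Y$ are at most $L^\varepsilon$ in absolute value in both. The difference of the two products is then at most $L^{C\varepsilon}$ times the sum of the nonnegative height differences. By Lemma 6.2 there is $c_0>0$ with
$${\sum}'\,\mathbb E\big[a_\sigma(|\nabla_\sigma g|+|\nabla_\sigma g|^2)\big]\lesssim L^{-c_0}. \tag{6.2}$$

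Choose $\ell=L^{c_1}\le L^{1/40}$ with $\kappa(\ell)\lesssim L^{c_0/2}$. Put $k=L^{c_2}$ with $c_2=\frac12\min(\gamma c_1,c_0/4)$. Let $f_k$ be the density obtained by shrinking $f$ about $z_0$ by the factor $k/L$.

*From one site to scale $k$.* The weights in $X_s(f_k)$ sum to $1+O(1/k)$. Hence $X_s(f_k)-\hat h(v_0,s)$ equals $O(1/k)\hat h(v_0,s)$ plus a combination of variables $\hat\eta,\hat d$ within distance $O(k)$ of $v_0$, with total absolute weight $O(k)$. By (4.4) and (6.2), its covariance with $g$ is
$$O\big(L^{2\varepsilon}k^{-1}+kL^\varepsilon\ell^{-\gamma}+kL^{-c_0/4}\big)=O(L^{-c}).$$

*From scale $k$ to scale $L$.* Let $\phi$ be the logarithmic potential with $-\Delta\phi=f_k-f$. It vanishes outside $D_1$, since both densities are radial and have mass one. It satisfies $|\phi|\lesssim\log L$ and the hypothesis of Lemma 5.1 with $\lambda(v)=k+|v-v_0|$. Therefore
$$\mathbb E\big[g\,(X_s(f_k)-X_s(f))\big]=\mathbb E[\mathcal L_\psi g]+\mathbb E[gV^\psi]+\mathbb E[g\mathcal R].$$
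The first term is $O(L^{-c_0}\log L)$ by (6.2). The weights of $V^\psi$ are $O(1/\lambda)$. So (4.3), used with $k$ in place of $\ell$, bounds the second term by $C\sqrt{\log L}\,(L^\varepsilon k^{-\gamma}+L^{-c_0/4})$. Finally, $\|\mathcal R\|_2\lesssim k^{-1}\sqrt{\log L}$ by Proposition 4.2(2) and Lemma 6.1. ∎

*Proof of Theorem 2.4.* Order the times so that $t_1\le\dots\le t_n$. Around each $\Omega_i$ choose discs as above, the largest ones being pairwise disjoint, and a radial density $f^{(i)}$.

For $i=1,\dots,n$ in turn, replace $\hat h(v_i,t_i)$ first by $X_{t_i}(f^{(i)})$ and then by $X_{t_n}(f^{(i)})$. The factors already treated are combinations, with bounded total weight, of heights at time $t_n$ in other discs. So Lemma 6.3 justifies the first replacement. Theorem 2.3 and Lemma 6.1 justify the second. Thus
$$\mathbb E\prod_i\hat h(v_i,t_i)=\mathbb E\prod_iX_{t_n}(f^{(i)})+O(L^{-c}).$$
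The same formula holds for the $n$ points at the single time $t_n$ that have the same images $\Omega_i$. For those points, (2.2) is [BF, Theorem 1.3]. ∎

## 7. Proofs of Propositions 4.2 and 4.3

### 7.1 Dimers

For $x+m\ge0$ take white vertices $\circ(x,m)$ with $m\ge1$ and black vertices $\bullet(x,m)$ with $m\ge0$. Join $\circ v$ to those of
$$\bullet v,\qquad\bullet(v-e_2),\qquad\bullet(v+e_1-e_2)$$
that exist. Let $\mathsf D$ be the white-by-black matrix with entries $1,-1,a_m$ on these three edges.

The edges with indicators $\eta(v)$, $1-\eta(v)-d(v)$ and $d(v)$ form a perfect matching of this part of the hexagonal lattice. By (2.3), its conditional law in any box below level $N$ is the dimer measure with weights $|\mathsf D|$. A flip is the rotation of one hexagonal face. Conjugation by $(-1)^{x+m}$ makes all entries of $\mathsf D$ nonnegative, so $\mathsf D$ is a Kasteleyn matrix.

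Regard $K$ as a black-by-white matrix. We have
$$\Phi_{x,m}-\Phi_{x,m-1}+a_m\Phi_{x+1,m-1}=0,\qquad\Phi_{x,m-1}^{-1}-\Phi_{x,m}^{-1}+a_m\Phi_{x-1,m}^{-1}=0 .$$
Also, (2.4) vanishes for rows with $x+m<0$ and for columns on level $0$. The jump of the indicator in (2.4) produces a Kronecker delta, and we get
$$\mathsf DK=K\mathsf D=I. \tag{7.1}$$
It follows that for distinct edges $(\mathsf w_i,\mathsf b_i)$,
$$\mathbb P(\text{all are present})=\prod_i\mathsf D(\mathsf w_i,\mathsf b_i)\cdot\det[K(\mathsf b_i;\mathsf w_l)]. \tag{7.2}$$
Indeed, both sides define linear functionals on polynomials in the idempotent edge indicators. They agree on polynomials in $\eta$. By (7.1), both respect the relations stating that the indicators at a vertex sum to one. Working from the left boundary, these relations express every edge indicator through finitely many $\eta$'s.

The local approximation to $K$ at $\Omega=\Omega(v_0)$ is
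$$K_\infty(u;v)=\frac1{2\pi i}\int_{\overline\Omega}^{\Omega}\frac{\Phi_u(w)}{\Phi_v(w)}\frac{dw}w .$$
The path crosses $(0,\infty)$ if $m_u\ge m_v$, and $(-\infty,0)$ otherwise. Setting $a_m=a_1$ for $m\le0$, we regard $K_\infty$ as a kernel on the whole lattice. It satisfies (7.1) for the same reason as $K$.

For $u$ on level $m$, put
$$K^W(u;v)=K(u-e_1;v)+\alpha K(u;v)+\beta a_mK(u+e_1-e_2;v),$$
with $\alpha,\beta$ evaluated at $u$. We use the same notation for other kernels.

**Lemma 7.1.** *Let $r=|u-v|$. There are numbers $G_v>0$ such that for bulk sites*
$$|K(u;v)|\lesssim\frac{G_u}{G_v}(1+r)^{-1},\qquad|K^W(u;v)|\lesssim\frac{G_u}{G_v}(1+r)^{-3/2}, \tag{7.3}$$
*and $G_u\lesssim G_v$ for neighboring sites. After multiplying the entry $(u;v)$ of each kernel by $|\Phi_v(\Omega)/\Phi_u(\Omega)|$, we have*
$$|K_\infty(u;v)|\lesssim(1+r)^{-1},\qquad|K_\infty^W(v_0;v)|\lesssim(1+|v-v_0|)^{-2}, \tag{7.4}$$
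*and $|K-K_\infty|(u;v)\lesssim L^{-1/2}$ for $u,v$ within distance $L^{1/4}$ of $v_0$.*

The proof is in Section 8.

### 7.2 Proof of Proposition 4.2

For part 1 we may assume $k\le cL$. The number of particles in the segment has mean at most $(1-c)k$, because $K(v;v)=\arg\Omega/\pi+o(1)$. Its cumulants are linear combinations of traces of powers of the restricted kernel, so they are $O(k^{1+\varepsilon})$ by (7.3). Markov's inequality for a high central moment gives part 1.

Let $j^{(k)}$ and $W^{(k)}$ be obtained by keeping only the first $k$ terms of (4.1). Part 1 shows that $j$ has bounded moments and that $\|j-j^{(k)}\|_p\lesssim k^{-A}$. The covariance bound in part 2 follows from (7.2) and (7.3).

The rest depends on the next lemma. For one site it expresses the speed of growth as an entry of $K$, an identity found in [BF, CF, CFT].

**Lemma 7.2.** *Take at most four bulk sites $v^1,\dots,v^p$ whose $x$-coordinates are congruent modulo $3$ and whose mutual distances are at least $r\ge1$. Then*
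$$\mathbb E\prod_iW(v^i)=\det[K^W(v^i;v^l)]+O(r^{-A}).$$
*For one site we have $\mathbb Ej(v)=K(v-e_1;v)$ exactly.*

*Proof.* Use commuting symbols $[u;v]$ and define $\langle\prod_i[u^i;v^i]\rangle=\det[K(u^i;v^l)]$. Fix $x$ and write $u_n=(x-1,n)$ and $v_n=(x,n)$. By (7.1),
$$\operatorname{row}u_{n-1}-a_n\operatorname{row}v_{n-1}=\operatorname{row}u_n-\delta_{u_n},$$
$$\operatorname{col}v_n=\operatorname{col}v_{n-1}+a_n\operatorname{col}u_n-\delta_{v_{n-1}} .$$
Let $R$ be a product that contains neither the column $u_n$ nor the row $v_{n-1}$. The first relation gives
$$\big\langle[u_n;u_n]\big([u_{n-1};v_{n-1}]-a_n[v_{n-1};v_{n-1}]\big)R\big\rangle=\langle[u_n;v_{n-1}]R\rangle .$$
Combining this with the second relation, we obtain
$$\langle[u_n;v_n]R\rangle=\big\langle[u_n;u_n]\big(a_n-a_n[v_{n-1};v_{n-1}]+[u_{n-1};v_{n-1}]\big)R\big\rangle, \tag{7.5}$$
$$\langle[u_n;v_n][v_{n-1};v_{n-1}]R\rangle=\langle[u_n;u_n][u_{n-1};v_{n-1}]R\rangle . \tag{7.6}$$
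Iterating (7.5) until the boundary of the graph is reached reproduces (4.1). This proves the statement for one site.

For several sites, expand the determinant by linearity in its rows. Each site contributes an edge symbol or a symbol $[u_n;v_n]$, and we push every symbol of the second kind downward.

Sites with different $x$-coordinates never share a row or a column. So the column $u_n$ can occur in $R$ only through $[u_n;u_n]$, in which case the term vanishes. The row $v_{n-1}$ can occur only through $[v_{n-1};v_{n-1}]$, in which case we use (7.6). Otherwise we use (7.5). In the end only edge symbols remain, so by (7.2) every term is zero or a bounded multiple of a probability.

Let $k=\lceil r\rceil-1$. The terms in which all runs $[u_n;u_n][u_{n-1};u_{n-1}]\cdots$ have length at most $k$ never use (7.6), and they add up to $\mathbb E\prod W^{(k)}(v^i)$. There are $O(l^3)$ terms whose longest run has length $l>k$, and each is $O(l^{-A})$ by part 1. ∎

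Since $K_\infty(v-e_1;v)=\operatorname{Im}\Omega/\pi$, part 2 is proved. By inclusion–exclusion, $\mathbb E\prod\hat W(v^i)$ is given, with the same error, by the determinant with its diagonal set to zero. With (7.3) this yields, within a residue class,
$$|\operatorname{Cov}(W(v),W(v'))|\lesssim(1+|v-v'|)^{-3}. \tag{7.7}$$
Splitting the sum into three residue classes gives part 3. ∎

We also record a fourth moment bound. For a box $B$ of side $\ell$,
$$\Big\|\sum_{v\in B}b_v\hat W(v)\Big\|_4\lesssim\ell^{1+\varepsilon}\max_B|b_v| . \tag{7.8}$$
To see this, split $B$ into $O(\ell^\varepsilon)$ sublattices of spacing $3\lceil\ell^{\varepsilon/2}\rceil$. Newton's identities give, for real numbers $z_i$,
$$\Big(\sum z_i\Big)^4\le2\sum_{\text{distinct}}z_{i_1}z_{i_2}z_{i_3}z_{i_4}+C\Big(\sum z_i^2\Big)^2.$$
Apply this on one sublattice, with $|b_v|\le1$. The last term has mean $O(\ell^4)$. Let $E$ be the symmetric matrix $(1+|v-v'|)^{-3/2}$ on $B$. By Lemma 7.2 and (7.3), the sum over distinct indices has mean
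$$O\big((\operatorname{Tr}E^2)^2+\operatorname{Tr}E^4+1\big)=O(\ell^4).$$
The triangle inequality gives (7.8).

### 7.3 Conditioning on the outside of a box

Fix a bulk site $v_0$ and put $\Omega=\Omega(v_0)$. Conjugate all matrices as in (7.4). The three edge weights become
$$1,\qquad\frac{|\Omega|}{|\Omega-a_m|},\qquad\frac{a_m}{|\Omega-a_m|}.$$
Let $B_\ell$ be the subgraph induced by the sites within sup-distance $\ell$ of $v_0$. Let $\omega$ be the state of all other edges. Deleting the vertices covered by $\omega$ leaves a finite graph, with partition function $Z_\omega$ and inverse Kasteleyn matrix $K_\omega$. Given $\omega$, formula (7.2) holds with $K_\omega$ [Ke].

Let $Z_\omega(S)$ be the partition function after deleting a further set $S$ of vertices. By Jacobi's identity for complementary minors,
$$|\text{minor of }K_\omega\text{ with rows and columns }S|\le Z_\omega(S)/Z_\omega . \tag{7.9}$$

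**Lemma 7.3.** *There are $\gamma_0\in(0,1)$ and a Gibbs measure $\mathbb P_\infty$ for these weights on the whole lattice such that, for $\mathsf b,\mathsf w\in B_{\ell-2}$,*
$$\mathbb E_\infty\frac{Z_\omega(\mathsf b,\mathsf w)}{Z_\omega}\le1,\qquad\sum_{\mathsf b,\mathsf w\in B_{\ell-2}}\mathbb E_\infty\frac{Z_\omega(\mathsf b,\mathsf w)}{Z_\omega}\lesssim\ell^{4-\gamma_0}. \tag{7.10}$$
*Suppose that $\mathsf b,\mathsf w$ lie on the same level, and that $Z_\omega(\mathsf b,\mathsf w)$ is restricted to the event $\mathcal A$ that given sites of $B_{\ell-2}$ on higher levels are occupied. Then the first bound improves to $\mathbb P_\infty(\mathcal A)^{1/2}$.*

*Proof.* We work on the cylinder $x\in\mathbb Z/M\mathbb Z$ with $n$ empty sites, or holes, on each level. We let $M\to\infty$ with $n/M\to1-\arg\Omega/\pi$.

*Transfer matrices.* The holes form non-intersecting paths. Their transfer matrix from level $m-1$ to level $m$ is the $n$-th exterior power of $(|\Omega|+a_m\mathsf S)/|\Omega-a_m|$, where $\mathsf S$ is the cyclic shift with one entry multiplied by $(-1)^{n-1}$.

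This matrix is normal. Its top eigenvector $\Psi$ is the normalized Slater determinant with frequencies $\theta_l=2\pi(l-\frac{n+1}2)/M$, $1\le l\le n$. Up to a constant phase, $\Psi$ is a positive product of sines, and it does not depend on $m$. By the midpoint rule, the logarithm of the norm of the transfer matrix is
$$\frac M{2\pi}\int_{-\pi n/M}^{\pi n/M}\log\frac{\big||\Omega|+a_me^{i\theta}\big|}{|\Omega-a_m|}\,d\theta+O(1/M).$$
The integrand vanishes at $\theta=\pm(\pi-\arg\Omega)$. So the norms for $n\pm1$ holes are $1+o(1)$ times the norm for $n$ holes.

Divide by the norm for $n$ holes and call the result $\mathsf T_m$. Then $\mathsf T_m\Psi=\mathsf T_m^*\Psi=\Psi$, and these matrices with boundary vector $\Psi$ define a Gibbs measure on the cylinder. Let $\mathbb P_\infty$ be a subsequential local limit. Each quantity in the lemma depends on finitely many edges, so it suffices to bound it on the cylinder as $M\to\infty$.

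*Monomers.* Let $\mathsf c_x^+$ and $\mathsf c^-_x$ add and remove a hole at $x$, without signs. Deleting $\mathsf w=(x',m')$ starts a path, and deleting $\mathsf b=(x,m)$ ends one. The probability of $\omega$ contains the factor $Z_\omega$, which cancels the denominator. For $m\ge m'$ this gives
$$\mathbb E\frac{Z_\omega(\mathsf b,\mathsf w)}{Z_\omega}\le\big\langle\mathsf c_x^+\Psi,\ \mathsf T_m\cdots\mathsf T_{m'+1}\,\mathsf c_{x'}^+\Psi\big\rangle .$$
For $m<m'$ the same holds with $\mathsf c^-$ and with the two points exchanged. This proves the first bound.

Under the restriction to $\mathcal A$, the bound is the inner product of $\mathsf c_x^-\mathsf c_{x'}^+\Psi$ with the vector $\Psi\cdot\mathbb P(\mathcal A\mid\text{level }m)$. The norm of that vector is at most $\mathbb P(\mathcal A)^{1/2}$.

For the second bound, sum over $x,x'$ and use Cauchy–Schwarz. It then suffices to prove, for $r=|x-x'|\ge1$,
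$$\langle\mathsf c_x^\pm\Psi,\mathsf c_{x'}^\pm\Psi\rangle=\sum_{H\not\ni x,x'}\Psi(H\cup x)\Psi(H\cup x')\lesssim r^{-\gamma_0}. \tag{7.11}$$

*Decay.* We use a logarithmic tilt in the manner of McBryan and Spencer [MS]. For $0<\delta\le\frac12$ let
$$p(y)=1+\min(|y-x|,r),\qquad u=\delta\log p,\qquad u(H)=\sum_{y\in H}u(y),$$
with distances measured on the circle. Since $u(H\cup x')-u(H\cup x)=\delta\log(1+r)$, Cauchy–Schwarz bounds the sum in (7.11) by
$$(1+r)^{-\delta/2}\big(\mathbb Ee^{u(H)}\,\mathbb Ee^{-u(H)}\big)^{1/2},$$
where now $H$ has law $\Psi^2$.

Let $\Pi$ be the projection onto the frequencies $\theta_l$, so that $|\Pi(y,y')|\le|y-y'|^{-1}$. The two expectations are the determinants of the positive operators $\Pi e^{\pm u}\Pi$ on the range of $\Pi$. The inequality $\log z\le z-1$, applied to the eigenvalues of their product, gives
$$\log\big(\mathbb Ee^{u(H)}\,\mathbb Ee^{-u(H)}\big)\le\sum_{y,y'}|\Pi(y,y')|^2\big(\cosh(u(y)-u(y'))-1\big).$$
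Order each pair so that $p=p(y)<p(y')$, and put $l=|y-y'|$. The right side is at most
$$C\delta^2\sum_{p=1}^{r}\sum_{l\ge1}l^{-2}\log^2(1+l/p)\,(1+l/p)^{1/2}\le C'\delta^2\log(1+r).$$
A small fixed $\delta$ gives (7.11). ∎

**Lemma 7.4.** *For the particle system at time $t$ and $\ell\le L^{1/40}$,*
$$\|\mathbb E[\hat W(v_0)\mid\omega]\|_1\lesssim\ell^{-1-\gamma_0},$$
$$\|\mathbb E[\hat\eta(v_0)\mid\omega]\|_1+\|\mathbb E[\hat d(v_0)\mid\omega]\|_1\lesssim\ell^{-\gamma_0}.$$

*Proof.* We may assume that $\ell$ is large.

*Step 1: interior regularity.* Let $E=K_\omega-K_\infty$. Both $\mathsf DE$ and $E\mathsf D$ vanish in the interior of $B_\ell$. Take a cutoff $\chi$ that equals $1$ on $B_{\ell/4}$, vanishes outside $B_{\ell/2}$, and has increments $O(1/\ell)$. Applying (7.1) for $K_\infty$ on both sides gives
$$\chi E\chi=K_\infty\,[\mathsf D,\chi]\,E\,[\chi,\mathsf D]\,K_\infty .$$
The commutators have entries $O(1/\ell)$ and are supported at distance at least $c\ell$ from $v_0$. By (7.9), (7.10) and (7.4), the entries of $E$ in $B_{\ell-2}$ satisfy $\mathbb E_\infty\sum|E|\lesssim\ell^{4-\gamma_0}$. Using (7.4) for the two outer factors, we find, for $\mathsf b,\mathsf w\in B_{\ell/8}$,
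$$\mathbb E_\infty|E(\mathsf b;\mathsf w)|\lesssim\ell^{-\gamma_0},\qquad\mathbb E_\infty|E^W(v_0;v_0)|\lesssim\ell^{-1-\gamma_0}. \tag{7.12}$$
In particular $K_\omega\to K_\infty$ in probability as $\ell\to\infty$. Hence $\mathbb P_\infty$ satisfies (7.2) with kernel $K_\infty$. The proof of Proposition 4.2(1) then applies to $\mathbb P_\infty$ as well.

*Step 2: the current.* Apply (7.5) to $K_\omega$ a total of $k=\lfloor\ell/2\rfloor$ times. This shows that $K_\omega^W(v_0;v_0)-\mathbb E[W^{(k)}(v_0)\mid\omega]$ is a single minor. It consists of a run of $k$ particles above one symbol $[u_n;v_n]$. By (7.9) and the last part of Lemma 7.3, its mean absolute value is $O(\ell^{-A})$. Thus
$$\mathbb E_\infty\big|\mathbb E[W^{(k)}(v_0)\mid\omega]-K_\infty^W(v_0;v_0)\big|\lesssim\ell^{-1-\gamma_0}. \tag{7.13}$$

*Step 3: change of measure.* Let $\mathfrak m$ be the set of matching edges that touch $B_\ell$. We claim that its laws under $\mathbb P_t$ and $\mathbb P_\infty$ differ by $O(\ell^{-4})$ in total variation.

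Let $\mathsf A$ be the submatrix of $K_\infty$ on the vertices of $\mathfrak m$. It has size $O(\ell^2)$, and $\mathbb P_\infty(\mathfrak m)=\operatorname{wt}(\mathfrak m)|\det\mathsf A|$, where wt is the product of the edge weights. For fixed vertices $\mathsf b,\mathsf w$,
$$\sum_{\mathfrak m\text{ covering }\mathsf b,\mathsf w}\operatorname{wt}(\mathfrak m)\,|\text{cofactor of }\mathsf A\text{ at }(\mathsf b,\mathsf w)|\lesssim1 . \tag{7.14}$$

To prove (7.14), first replace $K_\infty$ by $K_{\omega'}$, where $\omega'$ is the outside of a much larger box. By (7.9), the cofactor is bounded by a sum over matchings that omit all vertices of $\mathfrak m$ except $\mathsf b$ and $\mathsf w$. Add the edges of $\mathfrak m$ that do not contain $\mathsf b$ or $\mathsf w$. The result is a matching that omits only the $\mathfrak m$-partners of $\mathsf b$ and $\mathsf w$, or a perfect matching if they are partners of each other.

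For each of the at most nine choices of partners, this operation is injective and changes weights by a bounded factor. So the expectation is $O(1)$ by (7.10). Now let the larger box grow, and use Step 1 and Fatou's lemma. This proves (7.14).

By (7.14) and Markov's inequality, all entries of $\mathsf A^{-1}$ are at most $L^{1/4}$ outside an event of $\mathbb P_\infty$-probability $O(\ell^4L^{-1/4})$. Outside that event, the bound $K-K_\infty=O(L^{-1/2})$ gives
$$\mathbb P_t(\mathfrak m)=\big(1+O(\ell^6L^{-1/4})\big)\,\mathbb P_\infty(\mathfrak m).$$
This proves the claim, since $\ell^6L^{-1/4}\le\ell^{-4}$.

The conditional law in the box is the same for both measures, and $|W^{(k)}|\lesssim\ell$. So (7.13) also holds under $\mathbb P_t$. Removing the truncation costs $O(\ell^{-A})$. Replacing the constant $K^W_\infty(v_0;v_0)$ by the mean costs a factor $2$. The bounds for $\eta$ and $d$ follow in the same way from the first estimate in (7.12). ∎

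### 7.4 Proof of Proposition 4.3

We may assume that $\ell$ is a large integer and that $b$ is supported in one residue class of $x$ modulo $3$. Cover its support by disjoint boxes of side $\ell$ from a fixed grid. Let $\mathcal G$ be generated by all edges that are not internal to one of these boxes. Given $\mathcal G$, the boxes are independent.

Conditioning deletes only boundary vertices of a box. The remaining matchings are therefore lozenge tilings of a union of simply connected regions. Such tilings are connected by flips [Th]. There are finitely many of them and their weights are bounded above and below, so the flips satisfy a Poincaré inequality with a constant $\kappa(\ell)$ depending only on $\ell$ and $a_\pm$. For uniform tilings of a simply connected region, the inverse spectral gap of the flip dynamics is polynomial in the area [LRS, RT]. This gives the last claim of the proposition.

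Tensorizing over the boxes gives $\mathbb E\operatorname{Var}(g\mid\mathcal G)\le\kappa(\ell)\mathcal E_t^U(g)$. With $V=\sum b_v\hat W(v)$, it follows that
$$|\operatorname{Cov}(g,V)|\le\|\hat g\|_2\,\|\mathbb E[V\mid\mathcal G]\|_2+\sqrt{\kappa(\ell)\mathcal E^U_t(g)}\,\|V\|_2 . \tag{7.15}$$
By Proposition 4.2(3), it remains to show that $\|\mathbb E[V\mid\mathcal G]\|_2\lesssim\ell^{-\gamma}\|b\|_*$ with $\gamma=\gamma_0/8$.

Let $\ell_1=\ell^{1-\gamma_0/4}$. The *core* of a box consists of its sites at sup-distance more than $\ell_1$ from the complement. By Proposition 4.2(3), the sites outside the cores contribute $O(\ell^{-\gamma}\|b\|_*)$. Let $V_B$ be the contribution of the core of $B$.

*Diagonal terms.* Apply Lemma 7.4 at each core site, with radius $\ell_1$, and use the tower property. This gives
$$\|\mathbb E[V_B\mid\mathcal G]\|_1\lesssim\ell^2\ell_1^{-1-\gamma_0}\max_B|b|\le\ell^{1-\gamma_0/2}\max_B|b|.$$
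Now use $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$ and (7.8) with $\varepsilon=\gamma_0/16$. We get $\|\mathbb E[V_B\mid\mathcal G]\|_2\lesssim\ell^{1-\gamma}\max_B|b|$. The squares sum to $O(\ell^{-2\gamma}\|b\|_*^2)$.

*Cross terms.* Let $v,v'$ lie in different cores, at distance $r\ge\ell_1$. Truncate both currents at length $c\sqrt r$. For small $c$, the truncated variables depend on disjoint sets of boxes, so they are conditionally independent. Hence, by (7.7),
$$\operatorname{Cov}\big(\mathbb E[W(v)\mid\mathcal G],\mathbb E[W(v')\mid\mathcal G]\big)=\operatorname{Cov}(W(v),W(v'))+O(r^{-A})=O(r^{-3}).$$
These terms sum to $O(\ell_1^{-1}\sum b_v^2)$. This proves (4.3).

For (4.4), use (7.15) with the single box $B_\ell$ centered at $v$. Since $|\hat\eta|,|\hat d|\le1$, Lemma 7.4 bounds their conditional expectations by $C\ell^{-\gamma_0/2}$ in $\|\cdot\|_2$. ∎

## 8. Asymptotic analysis of $K$

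We prove Lemma 7.1. As in [BF, D1], we split $K$ into a single and a double integral. The contours are chosen to work for all rates.

Let $\Omega_v=\Omega(v)$ and $S_v(z)=L^{-1}\log|e^{tz}\Phi_v(z)|=\operatorname{Re}F$. Set $G_v=e^{LS_v(\Omega_v)}$. For neighboring sites, $S_u(\Omega_u)-S_v(\Omega_v)=O(1/L)$, so $G_u\lesssim G_v$. All contours are symmetric under conjugation, and we describe their upper halves.

### 8.1 Deforming the contours

On the circle $|z|=\varrho$, the function $S_u$ is a concave function of $\cos\arg z$. This is because each $\log(\varrho^2+a^2-2a\varrho\cos\theta)$ is concave in $\cos\theta$. The concavity is uniform for $\varrho$ in compact subsets of $(0,\infty)$. Hence
$$S_u(w)\le S_u(\Omega_u)-c|w-\Omega_u|^2\qquad\text{for }|w|=|\Omega_u|,\ \operatorname{Im}w\ge0 . \tag{8.1}$$

By Hadamard's three circles theorem, $\max_{|z|=\varrho}S_v$ is convex in $\log\varrho$. At $\varrho=|\Omega_v|$ its derivative vanishes. Near that radius its second derivative is at least $-\partial_\theta^2S_v\ge c$, because $S_v$ is harmonic in $(\log\varrho,\theta)$. So the maximum exceeds $S_v(\Omega_v)$ quadratically near this radius, and by a fixed amount away from it.

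Let $\theta(\varrho)$ maximize $S_v(\varrho e^{i\theta})$ over $[\theta_0,\pi-\theta_0]$. For small $\theta_0$, the constraint is inactive near $|\Omega_v|$. On compact sets of radii it costs $O(\theta_0^2)$, since each $|z-a|$ increases with $\theta$.

For small $\varrho$, the function $S_v$ is large at every angle, because $\xi+\mu=\int_0^\mu|\Omega|^2|\Omega-a|^{-2}ds\ge c$. There we keep $\theta(\varrho)$ constant instead. For large $\varrho$, comparison with $\theta=\pi/4$ gives $S_v\ge c\varrho$, and eventually $\theta(\varrho)=\theta_0$.

For a small fixed $\theta_0$, the curve $\Gamma=\{\varrho e^{i\theta(\varrho)}\}$ therefore satisfies
$$S_v(z)\ge S_v(\Omega_v)+c\min(|z-\Omega_v|^2,|z-\Omega_v|). \tag{8.2}$$
By uniform concavity, $\theta(\varrho)$ is uniformly Lipschitz. So $\Gamma$ meets the circle $|w|=|\Omega_u|$ in one point $\zeta$, and
$$|w-z|\gtrsim|w-\zeta|+|z-\zeta|\qquad\text{on the two upper halves.} \tag{8.3}$$

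The $z$-integral in (2.4) produces the principal part of $e^{-tw}/\Phi_v(w)$ at the rates. Hence the full $w$-integrand is analytic in $\mathbb C\setminus\{0\}$, and we may take $\Gamma_0=\{|w|=|\Omega_u|\}$. Now move $\Gamma_a$ to $\Gamma\cup\overline\Gamma$ and collect the residue at $z=w$. We obtain $K=I_1+I_2$, where $I_2$ is the double integral over the new contours and
$$I_1=\frac1{2\pi i}\int_{\overline\zeta}^\zeta\frac{\Phi_u(w)}{\Phi_v(w)}\frac{dw}w .$$
The path is the right arc of the circle if $m_u\ge m_v$, and the left arc otherwise.

To treat $K^W$, put $u'=u+e_1-e_2$ and note that
$$\Phi_{u-e_1}+\alpha\Phi_u+\beta a_m\Phi_{u'}=q\,\Phi_{u'},\qquad q(w)=(w-\Omega_u)(w-\overline{\Omega}_u).$$
So for $r\ge2$, the entry $K^W(u;v)$ is $K(u';v)$ with the factor $q(w)$ inserted. (If $m_u=m_v$, the indicators of the three rows differ. The discrepancy is a sum of integrals of monomials, and these vanish for $r\ge2$.)

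Renaming $u'$ as $u$, it suffices to estimate $I_1$ and $I_2$ with a factor $q$, where either $q=1$ or $|q(w)|\lesssim|w-\Omega_u|+1/L$ on the upper half circle.

### 8.2 The double integral $I_2$

By (8.3), $|w-z|^{-1}\lesssim|w-\zeta|^{-1/2}|z-\zeta|^{-1/2}$. Points in opposite half planes are farther apart than their reflections, so the same bound covers them. For $q=1$, (8.1) and (8.2) then give $|I_2|\lesssim L^{-1/2}G_u/G_v$.

Let $\delta=|\Omega_u-\Omega_v|\gtrsim r/L$. The region in which $w$ and $z$ are both within $\delta/4$ of their saddle points contributes $O(1/(L\delta))\,G_u/G_v$. The rest contributes $O(L^{-1/2}e^{-cL\delta^2})\,G_u/G_v$. Thus
$$|I_2|\lesssim\frac{G_u}{G_v}\,\frac1{\sqrt L+r}. \tag{8.4}$$
For the other choice of $q$, the Gaussian factor in (8.1) gives an additional $L^{-1/2}$.

### 8.3 The single integral $I_1$

Let $n=|m_u-m_v|$ and $E=|\Phi_u(\zeta)/\Phi_v(\zeta)|$. In the angle $\theta$, the integrand is $e^{i\nu\theta}R(\theta)$, where $\nu$ is an integer with $n+|\nu|\gtrsim r$. Up to a constant, $R$ is $q$ times $n$ factors $(w-a_k)^{\pm1}$.

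Let $s$ be the angular distance to the nearer endpoint. On the chosen arc, the modulus of each of these $n$ factors is at most $e^{-cs}$ times its modulus at $\zeta$. Hence
$$|R|\lesssim E\,(|q(\zeta)|+s)\,e^{-cns},$$
$$|R^{(i)}|\lesssim E\,(1+n)^i\Big(|q(\zeta)|+s+\frac1{1+n}\Big)e^{-cns},\qquad i=1,2.$$
If $|\nu|\le1+n$, integrate the first bound. Otherwise integrate by parts twice. In both cases,
$$|I_1|\lesssim E\Big(\frac{|q(\zeta)|}{1+r}+\frac1{(1+r)^2}\Big). \tag{8.5}$$

### 8.4 Proof of Lemma 7.1

The point $\zeta$ lies on both contours, so $E\le e^{-cL|\zeta-\Omega_u|^2}G_u/G_v$. Together with (8.4) and (8.5), this gives the bound on $K$ in (7.3), and also
$$|K^W(u;v)|\lesssim\frac{G_u}{G_v}\Big(\frac1{(1+r)^2}+\frac1{\sqrt L\,(1+r)}\Big).$$
Since $r\lesssim L$, (7.3) follows.

Estimate (8.5) applies to $K_\infty$ for all $r$, with $\zeta=\Omega$. Since $q(\Omega)=0$ for $K^W_\infty$, this proves (7.4).

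Finally, let $u,v$ be within distance $L^{1/4}$ of $v_0$. Then $\Omega_u$, $\Omega_v$ and $\zeta$ are within $O(L^{-3/4})$ of $\Omega$. Because $\Omega_u$ and $\Omega_v$ are critical points, $G_u/G_v$ is comparable to $|\Phi_u(\Omega)/\Phi_v(\Omega)|$. After conjugation, $I_2$ is therefore $O(L^{-1/2})$. The difference $I_1-K_\infty$ consists of two integrals of bounded functions over segments of length $O(L^{-3/4})$. This completes the proof. ∎
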